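\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\title{Equivalence and representation of indefinite integral quadratic forms in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{}
\newtheorem{definition}{Definition}
\def\pf{\noindent{\it Proof.} }
\def\qed{\hfill$\Box$\medskip}
\def\ZZ{{\mathbb Z}}\def\QQ{{\mathbb Q}}\def\FF{{\mathbb F}}
\def\oo{{\cal O}}\def\p{{\mathfrak p}}\def\sc{{\mathfrak s}}
\def\OO{{\rm O}}\def\hh{{\sf H}}\def\XX{{\cal X}}
\def\e{\varepsilon}\def\s{\sigma}\def\La{\Lambda}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\maketitle
\begin{quote}
{\bf\footnotesize Let $A$ be an indefinite integral quadratic form in $m\geq5$ variables and let $B$ be any nonsingular integral form. We show that the equation $X^tAX=B$ can be decided, and solved in integers, in random polynomial time, once the primes dividing $\det A\det B$ are known. The number of variables is part of the input and no unproved hypothesis is used. Conversely, finding an integral equivalence is as hard as factoring. The local part of the algorithm works over every dyadic field.}
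\end{quote}

\section{Introduction}

Quadratic lattices over local fields are classified in [OM] and, in terms of BONGs, in [B1]. The representation problem is solved in [OM1] and [B2], and the relative spinor norms are calculated in [HSX] and [B3]. One purpose of this theory is global. Let $A,B$ be nonsingular symmetric integer matrices of sizes $m\geq3$ and $n\leq m$, with $A$ indefinite. Together with strong approximation, the local results tell whether
\begin{equation}\label{main}X^tAX=B\end{equation}
has a solution in integers. They do not tell how to find one, or at what cost. For $m=n$ this question is discussed by Conway and Sloane [CS, Ch.~15, \S11].

Our main result, Theorem 5.1, answers it for $m\geq5$, and more generally when $A$ is isotropic. Suppose that the entries of $A,B$ are bounded by $H\geq2$ and that the primes dividing $\det A\det B$ are given. Then (\ref{main}) can be decided and solved in expected time polynomial in $m$ and $\log H$. The solution has entries at most $H^{m^C}$, with $C$ absolute. If $A$ is anisotropic, so that $m=3$ or $4$, we obtain only the decision.

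For fixed $m$, bounds polynomial in $H$ for the least equivalence were conjectured by Masser. They were proved by Dietmann [D] for cube-free determinants and by Li and Margulis [LM] in general. A search within such bounds takes exponential time. The complexity of these problems in fixed dimension, and their relation to factoring, were studied by Hartung [H]. Algorithms that decide isometry are given in [BKM, Algorithm 7] and [KLS], and practical methods for finding isometries in [DH]. As far as we know, when $m$ varies no polynomial bound was known for the time needed to solve (\ref{main}), or even for the length of the shortest equivalence.

The proof has a local, a rational and an adelic part. In \S2 we shrink the larger lattice or split off a component of the smaller one, as in [HSX] and [B3]. The new point is that only polynomially many lattices occur along the way, so all branches can be followed. In \S3 we combine the reduction of indefinite forms [IS], Simon's use of the $2$-class group [S] and Castel's completion of a subform [C]. In \S4 we use Eichler transformations and Kneser neighbours, arranged so that no denominator has to be factored.

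\medskip
We follow the notation of [OM], except that the bilinear form is written $x\cdot y$, so $Q(x)=x\cdot x$. Spaces and lattices are regular unless they are called totally isotropic. A lattice $L$ is integral if $L\subseteq L^\sharp$. We write $L(c)$ for $L$ scaled by $c$, and $\hh=A(0,0)$. A representation is an isometric embedding. The spinor norm is normalized by $\theta(\tau_u)=Q(u)$, where $\tau_u$ is the symmetry in $u$. We put
$$\chi=(\det,\theta):\OO(V)\longrightarrow\{\pm1\}\times F^\times/F^{\times2},$$
$\OO'(V)=\ker\chi$ and $\OO'(L)=\OO(L)\cap\OO'(V)$. If $e$ is isotropic and $w\perp e$, then $\OO'(V)$ contains the Eichler transformation
$$E(e,w)x=x+(x\cdot e)w-(x\cdot w)e-\tfrac12Q(w)(x\cdot e)e.$$
Throughout, $S$ is a finite set of primes containing $2$, and $R=\ZZ[1/S]$.

Consider an algorithm whose input consists of rational matrices of size at most $m$ and height at most $H$, where $m,H\geq2$. A set $S$ is given as a list and its height is the product of its elements. We call a number or matrix {\em small} if its height is at most $H^{m^{O(1)}}$. The algorithm is {\em efficient} if it is of Las Vegas type (it uses random bits but never errs), its expected time is polynomial in $m$ and $\log H$, and its output is small. Examples are linear algebra over $\QQ$ and $\ZZ$, orthogonalization, the Chinese remainder theorem, primality testing, and finding square roots and zeros of quadratic forms modulo a prime. A bounded number of efficient steps may be composed, and a product of $m^{O(1)}$ small matrices is small. A step that is iterated $m$ times needs a separate argument.

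Besides the standard theory in [OM] and the two theorems recalled in \S5, we use the following results.

\begin{fact}\rm (Wall; see [T, Ch.~11].) If $\s\in\OO(V)$, define a bilinear form on $(1-\s)V$ by $[x-\s x,y]=x\cdot y$. Then $\theta(\s)$ is the determinant of $2[\,\cdot\,,\cdot\,]$.
\end{fact}

\begin{fact}\rm [LLL] If $\Phi$ is a positive definite rational form on $\ZZ^d$, one can efficiently find a basis with $\prod\Phi(x_i)\leq2^{d(d-1)/2}\det\Phi$.
\end{fact}

\begin{fact}\rm (Gauss, Shanks, Lagarias; see [BS].) Given the factored discriminant of a quadratic field, one can efficiently find binary forms generating the $2$-Sylow subgroup of its class group.
\end{fact}

\begin{fact}\rm There is an absolute integer $c$ such that every $q\geq3$ has a nontrivial real Dirichlet character $\xi$ with the following property. If $\xi(a)=-1$ and $x\geq q^c$, then at least $x/(2\varphi(q)\log x)$ primes up to $x$ are $\equiv a\pmod q$. This follows from [TZ, Theorem 1.4] for cyclotomic fields, where $\xi$ is the exceptional character if there is one.
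\end{fact}

\section{The local problem}

In this section $F$ is either $\QQ_p$, where the odd prime $p$ is part of the input, or a fixed dyadic local field, on which the implied constants may depend. As usual $\oo$ is the ring of integers and $\p=\pi\oo$ is the prime ideal. To compute a matrix over $F$ means to compute it modulo $\p^k$, for a given $k$. Polynomial time means expected time polynomial in $k$, $\log p$, the rank $m$ and the orders of the data.

The first lemma is Householder's choice of signs. We need it over $\QQ$ as well.

\begin{lemma} Let $z_1,\ldots,z_m$ be an orthogonal basis of $V$ and let $\s\in\OO(V)$ be given by its matrix in this basis.

(i) Over $\QQ$, one can efficiently write $\s$ as a product of at most $2m$ symmetries.

(ii) Over $F$, suppose that $h\geq1$, that $|\ord Q(z_i)|\leq h$ and that the entries of $\s$ have orders $\geq-h$. Then $\s$ is a product of at most $2m$ symmetries $\tau_u$, where the coordinates of $u$ have orders $\geq-O(mh)$ and $\ord Q(u)=O(mh)$. The vectors $u$, and hence $\chi(\s)$, can be computed in polynomial time from $\s$ modulo $\p^{k+O(mh)}$.
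\end{lemma}

\pf Let $\s_0=\s$ and suppose that $\s_{j-1}z_i=\e_iz_i$ for $i<j$, with $\e_i=\pm1$. Let $c_j$ be the $j$th diagonal entry of $\s_{j-1}$. Choose $\e_j=\pm1$ such that $\kappa_j=c_j-\e_j$ is nonzero and, in case (ii), $\ord\kappa_j\leq\ord2$. Put $u_j=\s_{j-1}z_j-\e_jz_j$ and $\s_j=\tau_{u_j}\s_{j-1}$. Then $Q(u_j)=-2\e_j\kappa_jQ(z_j)\neq0$ and $\s_jz_i=\e_iz_i$ for $i\leq j$. So $\s=\tau_{u_1}\cdots\tau_{u_m}D$, where $D=\diag(\e_i)$ is a product of some of the $\tau_{z_i}$.

We have $u_j\cdot\s_{j-1}x=-\e_jz_j\cdot(\s_{j-1}-D)x$, and therefore
$$(\s_j-D)x=(\s_{j-1}-D)x-\frac{z_j\cdot(\s_{j-1}-D)x}{\kappa_jQ(z_j)}\,(\s_{j-1}-D)z_j.$$
This is Gaussian elimination on $\s-D$, with pivots $\kappa_j$. Hence the coordinates of $u_j$ are minors of $\s-D$ divided by the leading minor $\kappa_1\cdots\kappa_{j-1}$. In case (ii) this minor has order at most $m\ord2$. All the statements follow. \qed

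If $J$ is unimodular, $L$ is integral and $\phi:J\to L$ is linear, we denote by $\phi^*:L\to J$ its adjoint. Thus $\phi$ is a representation iff $\phi^*\phi=1$.

\begin{lemma} If $\phi^*\phi\equiv1\pmod{\p^k}$, with $k>2\ord2$, then $\phi(\phi^*\phi)^{-1/2}$ is a representation congruent to $\phi$ modulo $\frac12\p^k$.
\end{lemma}

\pf The coefficients of the binomial series are $(-\frac14)^j\binom{2j}j$, and $\binom{2j}j$ is even for $j\geq1$. So the series converges to a self-adjoint operator $\equiv1\pmod{\frac12\p^k}$. \qed

\begin{definition}\rm For odd $p$ the {\em blocks} are $\langle1\rangle$ and $\langle\Delta\rangle$, with $\Delta$ a nonsquare unit. For dyadic $F$ they are fixed representatives of the finitely many classes of unimodular lattices of rank $1$ or $2$. A lattice with a given basis is {\em standard} if it is an orthogonal sum of components $(C_i\perp\hh^{k_i})(\pi^i)$, with distinct $i$, where $C_i$ is an orthogonal sum of blocks of total rank at most $4$.
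\end{definition}

There is only a bounded number of standard components of given scale and rank.

\begin{lemma} A lattice can be put in standard form in polynomial time.
\end{lemma}

\pf Pivoting on entries of least order splits it into scaled unimodular lattices of rank at most $2$. A unimodular lattice of rank at least $5$ splits off $\hh$ [OM, 92:1, 93:18]. So we repeatedly split $\hh$ off a summand of rank $5$ or $6$, and at the end we write what remains as a sum of blocks. Each step asks for an isometry in bounded rank. It is found modulo $4\p$, by exhaustive search if $F$ is dyadic and by computing square roots and zeros over $\FF_p$ otherwise. It is then lifted by Lemma 2.2. \qed

\begin{lemma} Let $F$ be dyadic, $J$ unimodular and $L$ integral. If $\phi,\psi:J\to L$ are representations with $(\phi-\psi)^*L\subseteq8\p J$, then $\psi=\s\phi$ for some $\s\in\OO'(L)$.
\end{lemma}

\pf Put $\mu=\phi+\psi$ and $\kappa=\mu^*\phi=2+(\psi-\phi)^*\phi$. Then $\kappa/2\equiv1\pmod{4\p}$, $\kappa+\kappa^*=\mu^*\mu$ and $\mu^*L\subseteq2J$. It follows that $\s_1=1-\mu\kappa^{-1}\mu^*$ satisfies $\s_1^*\s_1=1$, $\s_1L\subseteq L$ and $\s_1\phi=-\psi$. If $J$ has rank $d$, then $\det\s_1=\det(-\kappa^{-1}\kappa^*)=(-1)^d$. In 1.1 we have $[\mu x,\mu y]=\kappa x\cdot y$. So $\theta(\s_1)=\det(2\kappa)\det J=\det J$, since $1+4\p$ consists of squares. The isometry $\s_2=1-2\psi\psi^*$ of $L$ is $-1$ on $\psi J$ and $1$ on its complement, so $\chi(\s_2)=\chi(\s_1)$. Take $\s=\s_2\s_1$. \qed

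Put $\ell=\max\{2,4\ord2\}$. If $L$ is integral and $v\in L$ satisfies $v\cdot L=\oo$, put $L_v=\{x\in L\mid x\cdot v\in\p\}$.

\begin{lemma} Let $L=P\perp T$, where $\sc T\subseteq\p^{\ell+1}$ and $P=P_0\perp\cdots\perp P_\ell$ is standard, with $P_i$ either $\p^i$-modular or zero. Let $J$ be a block. In polynomial time one can find:

(i) a bounded number of primitive vectors $v'\in P_0$ such that every $L_v$ equals $\s L_{v'}$ for some $v'$ and some $\s\in\OO'(L)$;

(ii) a bounded number of representations $\psi:J\to P$ such that every representation $J\to L$ equals $\s\psi$ for some $\psi$ and some $\s\in\OO'(L)$.
\end{lemma}

\pf Note that $L_v$ depends only on the line spanned by the image of $v$ in $P_0/\p P_0$.

Suppose that $p$ is odd. Let $G\subseteq\OO(L)$ be generated by the $\tau_u$ with $u\in L$ and $Q(u)$ a unit. It induces the full orthogonal group of $P_0/\p P_0$, so by Witt's theorem it has at most three orbits on lines. They are distinguished by the square class of $Q(v)$ in $\FF_p$. If $x,y\in L$ and $Q(x)=Q(y)$ is a unit, then one of $Q(x\pm y)$ is a unit, so $y\in Gx$. Also $L$ and $P_0$ represent the same units. Hence we can list, inside $P_0$, representatives of the $G$-orbits in both (i) and (ii). The group $\chi(G)$ has order at most $4$, and each of its elements comes from a product of at most two symmetries of $P_0$. Applying these products to our representatives gives the required lists.

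Suppose that $F$ is dyadic. Let $e_i,f_i$ be the usual basis of $\hh^k$ and let $x\in\hh^k$ be nonzero. Some coordinate of $x$ divides all the others, say that of $f_i$. Then $x=\alpha e_i+\beta(f_i+w)$, with $w\in\hh^k$ orthogonal to $e_i,f_i$, and $E(e_i,-w)$ moves $x$ into the $i$th plane. Two planes can be interchanged, up to sign, by a product of transformations $E(e_i,\pm f_j)$. So $\OO'(\hh^k)$ moves $x$ into the first plane. A second vector can then be moved into the first two planes without moving $x$. We do this in each $P_i$. Let $C$ be the sum of the $C_i(\pi^i)$ and of the first two hyperbolic planes of each $P_i$, or of all of them if there are fewer. Then $C$ has bounded rank, and $\OO'(L)$ moves any two vectors of $L$ into $C\perp T$.

For (i) we take representatives of the nonzero vectors of $C\cap P_0$ modulo $\p$. For (ii) let $Y$ run through representatives modulo $16\p$ of the linear maps $J\to C$ with $Y^*Y\equiv1\pmod{16\p}$, and take $\psi=Y(Y^*Y)^{-1/2}$. Indeed, let $\phi=\phi_C+\phi_T$ be a representation $J\to C\perp T$. As $\sc T\subseteq16\p$, we have $\phi_T^*L\subseteq16\p J$. So $\phi_C$ is congruent modulo $16\p$ to one of the $Y$. By Lemma 2.2 the corresponding $\psi$ satisfies $(\phi-\psi)^*L\subseteq8\p J$, and Lemma 2.4 applies. \qed

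Let $M,N$ have the same rank. We call two representations $\phi,\phi':N\to M$ {\em equivalent} if $\chi(\phi^{-1}\phi')=1$. A {\em complete list} contains one representation from each class. Its length is bounded, and it is empty iff $M$ does not represent $N$.

\begin{theorem} If $M,N$ are integral lattices of rank $m$ and $h=\ord\det M+\ord\det N$, then a complete list can be computed modulo $\p^k$ in time polynomial in $m,h,k$ and $\log p$.
\end{theorem}

\pf Write $N=J_1\perp\cdots\perp J_r$, where the $J_j$ are scaled blocks with $\sc J_1\supseteq\cdots\supseteq\sc J_r$, and put $N_j=J_j\perp\cdots\perp J_r$. Put $M$ in standard form and let $T_s$ be the sum of its components of scale contained in $\p^{s+\ell+1}$.

A {\em state} is a triple $(j,s,L)$ such that $1\leq j\leq r+1$, $0\leq s\leq h$, $\sc N_j\subseteq\p^s$, and $L=P\perp T_s$ is a standard lattice of the same rank as $N_j$, where the components of $P$ have scales among $\p^s,\ldots,\p^{s+\ell}$. There are at most $(h+1)m^{O(1)}$ states, and $(1,0,M)$ is one of them. For each state we compute a complete list of representations $N_j\to L$, working in decreasing lexicographic order of $(j,s,\ord\det L)$. For $j=r+1$ both lattices are zero. For $j\leq r$ let $P_0$ be the component of $P$ of scale $\p^s$. We apply Lemma 2.5 after scaling by $\pi^{-s}$, which does not affect $\OO'(L)$. There are three cases.

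1. $\sc N_j=\p^s$. Up to $\OO'(L)$, a representation $N_j\to L$ restricts on $J_j$ to one of the $\psi$ of Lemma 2.5(ii). It then maps $N_{j+1}$ into $P'\perp T_s$, where $P=\psi J_j\perp P'$. The Jordan components of $P'$ have scales among those of $P$. So putting $P'$ in standard form gives a state $(j+1,s,L')$.

2. $\sc N_j\subseteq\p^{s+1}$ and $P_0=0$. Then $(j,s+1,L)$ is a state, and we copy its list.

3. $\sc N_j\subseteq\p^{s+1}$ and $P_0\neq0$. The image of $N_j$ in the nondegenerate space $P_0/\p P_0$ is orthogonal to itself, so it lies in a hyperplane. Hence, up to $\OO'(L)$, every representation of $N_j$ has its image in one of the lattices
$$L_{v'}=(P_0)_{v'}\perp P_1\perp\cdots\perp P_\ell\perp T_s$$
of Lemma 2.5(i). Since $\p P_0\subseteq(P_0)_{v'}\subseteq P_0$, the Jordan components of $(P_0)_{v'}$ have scales among $\p^s,\p^{s+1},\p^{s+2}$. As $\ell\geq2$, we get a state $(j,s,L')$ with $\ord\det L'=\ord\det L+2$.

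In cases 1 and 3 every representation $\phi':N_{j+1}\to L'$, resp.\ $\phi':N_j\to L'$, gives a representation $N_j\to L$, and equivalent $\phi'$ give equivalent results. So the lists already computed give a bounded number of representations that meet every class. We remove repetitions by Lemma 2.1(ii). The lemma applies with $h+O(1)$ in place of $h$, because the entries of $\phi^{-1}$ have orders $\geq-h$.

All the maps involved are representations between lattices whose Gram matrices are known exactly. Their matrices are integral, so composing them causes no loss of precision. It is therefore enough to compute each of them modulo $\p^{k+O(m(h+1))}$. \qed

\section{The rational problem}

In this section lattices are over $\ZZ$.

\begin{lemma} Let $f$ be a quadratic form with integer coefficients which is nonzero modulo every prime dividing $a$. One can efficiently find $x$ with $f(x)$ prime to $a$.
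\end{lemma}

\pf Let $y_1,y_2,\ldots$ be the basis vectors and their sums in pairs. No prime factor of $a$ divides all the $f(y_i)$. Let $a_i$ be the largest divisor of $a/(a_1\cdots a_{i-1})$ prime to $f(y_i)$, which is found by taking gcd's. The $a_i$ are coprime in pairs and their product is $|a|$. Take $x\equiv y_i\pmod{a_i}$ for all $i$. \qed

\begin{lemma} Given coprime integers $a$ and $q\geq1$, one can efficiently find a positive integer $\equiv a\pmod q$, together with its prime factorization.
\end{lemma}

\pf We may assume that $q\geq3$. Let $x=q^c$, as in 1.4. Choose a random unit $b$ modulo $q$ and random $y,y_1,y_2\in[1,x]$ congruent to $a,b,ab^{-1}$ respectively. Return $y$ if it is prime, return $y_1y_2$ if $y_1,y_2$ are both prime, and otherwise repeat. If $\xi(a)=-1$, then $y$ is prime with probability at least $1/(2\log x)$. If $\xi(a)=1$, then $\xi(y_1)=\xi(y_2)=-1$ with probability $1/2$. So in both cases we succeed with probability at least $1/(8\log^2x)$. \qed

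\begin{lemma} Let $\delta\in R^\times$ be an integer. For $v\in S\cup\{\infty\}$ let $\e_v$ be signs with product $1$, such that $\e_v=1$ if $\delta$ is a square in $\QQ_v$. One can efficiently find integers $s,a,b$ such that $s\in R^\times$, $a$ is positive and prime to $S$, $b^2\equiv\delta\pmod a$, and $(sa,\delta)_v=\e_v$ for all $v\in S\cup\{\infty\}$. Moreover $(sa,\delta)_p=1$ for $p\notin S$.
\end{lemma}

\pf We may assume that $K=\QQ(\sqrt\delta)$ is quadratic. By [OM, 71:19] there is $t\in\QQ^\times$ with $(t,\delta)_v=\e_v$ for $v\in S\cup\{\infty\}$ and $(t,\delta)_p=1$ for $p\notin S$. The inert primes outside $S$ occur in $t$ to even powers. So $t$ is the norm of a fractional ideal times an element of $R^\times$.

The ideal norm induces a homomorphism $\nu$ from the class group to $\QQ^\times/R^\times{\rm N}(K^\times)$, a group of exponent $2$. So its image is generated by the images of the classes given by 1.3. Consider the Hilbert symbols with $\delta$ of $-1$, of the primes in $S$, and of the norms of ideals in these classes. Some product of them equals $(\e_v)$, and we find one by linear algebra over $\FF_2$. Let $\mathfrak c$ be the corresponding product of classes, represented by a reduced form. By Lemma 3.1 this form properly represents a small integer $\pm a$ prime to $S$. This gives a square root of the discriminant of $K$ modulo $a$, and hence $b$. As $a$ represents $\nu(\mathfrak c)$, a second linear system gives a squarefree $s$. For the last statement note that $\delta$ is a square in $\QQ_p$ if $p\mid a$. \qed

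If $L$ is integral and $T\subseteq\QQ L$ is totally isotropic, put $L_T=(L\cap T^\perp)/(L\cap T)$. This is an integral lattice. Writing the Gram matrix of $L$ in a basis adapted to $T\subseteq T^\perp$ shows that $\det L_T$ divides $\det L$.

\begin{lemma} If $L$ is integral of rank $d$, one can efficiently find a totally isotropic subspace $T$, possibly zero, and vectors of $L$ giving a basis of $L_T$ whose Gram matrix has entries at most $2^{d^2}|\det L|$.
\end{lemma}

\pf Take an orthogonal basis of $\QQ L$. Let $\iota$ be the involution that multiplies each basis vector $z$ by the sign of $Q(z)$, and let $\Phi(x)=x\cdot\iota x$. If $T$ is totally isotropic, then $T^\perp$ is the $\Phi$-orthogonal sum of $T$ and the $\iota$-stable space $(T+\iota T)^\perp$. So the quotient of $\Phi$ on $T^\perp/T$, which we also call $\Phi$, satisfies $(x\cdot y)^2\leq\Phi(x)\Phi(y)$ and $\det_\Phi L_T=|\det L_T|$.

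Start with $T=0$ and apply 1.2 to $L_T$. If all basis vectors have $\Phi(x_i)\geq1$, the required bound follows. If $\Phi(x_i)<1$, then the integer $Q(x_i)$ is zero. We add $x_i$ to $T$ and repeat. This multiplies $\det_\Phi(L\cap T)$ by $\Phi(x_i)$, so $\det_\Phi(L\cap T)\leq1$ throughout. Hence the Pl\"ucker coordinates of $T$ stay small. If each step starts from the Hermite normal form of $L\cap T$, all steps have uniformly small data. \qed

\begin{lemma} If $L$ is integral of rank $d\leq7$ and $\det L\in R^\times$, one can efficiently find a maximal totally isotropic subspace of $V=\QQ L$.
\end{lemma}

\pf Let $W$ be the anisotropic part of $V(-1)$. Its dimension $r$, signature, determinant and Hasse symbols are computed from those of $V$. For $p\notin S$ the space $W_p$ has an orthogonal basis with unit values. From these invariants we construct an integral lattice $K$ with $\QQ K\cong W$ and $\det K\in R^\times$.

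For $r\leq1$ this is clear. If $r=2$, then $W\cong[t,-t\delta]$ with $\delta\in R^\times$ a squarefree integer. The symbols $(t,\delta)_v$ are known and are trivial outside $S\cup\{\infty\}$. Lemma 3.3 gives $s,a,b$, and we take the Gram matrix $s\left(\begin{smallmatrix}a&b\\b&(b^2-\delta)/a\end{smallmatrix}\right)$. If $r\geq3$, choose a squarefree integer $c\in R^\times$, represented by $W_\infty$, such that $\ord_p(c\det W)$ is odd for all $p\in S$. Then $W\perp[-c]$ is isotropic everywhere locally. So $W\cong[c]\perp W'$, and we continue with $W'$.

The lattice $L'=L\perp K$ spans a hyperbolic space. We enlarge it to a maximal integral lattice by adjoining, as long as possible, vectors $x\in L'^\sharp\cap p^{-1}L'$ with $p\in S$, $x\notin L'$ and $Q(x)\in\ZZ$. For $p=2$ such a vector is found by exhaustive search. For odd $p$ it is a zero of the form $pQ$ on the $\FF_p$-space $(L'^\sharp\cap p^{-1}L')/L'$. The resulting lattice $L'$ is unimodular. Indeed, a hyperbolic space contains a unimodular lattice $\La$, and $L'+(\La\cap L'^\sharp)$ is its own dual.

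By Lemma 3.4 we are reduced to finitely many Gram matrices, for which exhaustive search takes bounded time. We get a totally isotropic subspace of $\QQ L'$ of dimension $(d+r)/2$. It meets $V$ in dimension at least $(d-r)/2$, which is the Witt index of $V$. \qed

\begin{lemma} If $L$ is integral and isotropic, of any rank $d$, and $\det L\in R^\times$, one can efficiently find an isotropic vector.
\end{lemma}

\pf We may assume that $d\geq8$. We construct $v_1,\ldots,v_6\in L$ with Gram determinants $d_j=\det(v_i\cdot v_k)_{i,k\leq j}\neq0$, $d_0=1$. We require that $v_1,\ldots,v_j$ span a primitive sublattice $U_j$, that $d_{j-1}$ and $d_j$ have no common prime factor outside $S$, and that $d_1>0>d_2$.

Given $U_j$, let $f(x)$ be the Gram determinant of $v_1,\ldots,v_j,x$, and let $q$ be the largest divisor of $d_j$ prime to $S$. If $p\mid q$, the radical of $U_j/pU_j$ is a line. As $L/pL$ is nondegenerate, some $x\in L$ is not orthogonal to this line modulo $p$, and then $p\nmid f(x)$. So Lemma 3.1 gives $x$ with $f(x)$ prime to $q$. Choose $y\in L$ with $f(y)\neq0$, of the required sign if $j\leq1$. Adding a sufficiently large multiple of $qy$ to $x$ gives $f(x)$ the sign of $f(y)$. Let $U_{j+1}$ be the saturation of $U_j+\ZZ x$. Then $d_{j+1}$ is $f(x)$ divided by a square, as required. There are only six steps, so this is efficient.

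Adjoin to $\QQ U_6$ a new vector $v_7$, orthogonal to $v_1,\ldots,v_5$, with $v_6\cdot v_7=1$ and $Q(v_7)=z$. The new determinant is $d_7=zd_6-d_5$. By Lemma 3.2 we can choose $z\in R$ such that $d_7$ is an integer with known factorization and prescribed sign. Since $U_6$ is indefinite, the sign can be chosen so that both indices of inertia of the new space are at least $2$. By Meyer's theorem its Witt index is then at least $2$. Multiply $v_7$ by the $S$-part of $d_6$, to get an integral lattice, and add the prime factors of $d_7$ to $S$. Lemma 3.5 gives a totally isotropic plane, and this plane meets the hyperplane $\QQ U_6$. \qed

\begin{theorem} Let $M,N$ be integral lattices with determinants in $R^\times$. One can efficiently

(i) find a maximal totally isotropic subspace of $V=\QQ M$;

(ii) find a representation of $U=\QQ N$ by $V$, or show that there is none.
\end{theorem}

\pf (i) We repeat the following round. Test for isotropy by the local invariants, find an isotropic vector $x$ by Lemma 3.6, pass to the lattice on $x^\perp/\QQ x$, and apply Lemma 3.4. Every round after the first starts with a Gram matrix whose entries are at most $2^{m^2}|\det M|$ and whose determinant divides $\det M$. So all rounds have uniformly small input and output. The vectors found are lifted to $M$ by products of at most $m$ small matrices.

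(ii) Let $n=\dim U$. The graph of a representation is a totally isotropic subspace of dimension $n$ of $V\perp U(-1)$. By (i) we find such a subspace $T$, or show that there is none. If $T$ projects onto $U$, it is a graph. Otherwise let $U_1\neq U$ be its projection and let $0\neq t\in T\cap V$. From fixed orthogonal bases of $V$ and $U$ choose $v$ and $u$ with $t\cdot v\neq0$ and $u\notin U_1$. One of $v+u$, $2v+u$ is anisotropic; call it $w$. Then $T=(T\cap w^\perp)\oplus\QQ t$, so $\tau_wT$ projects onto $U_1+\QQ u$. After at most $n$ such symmetries, all uniformly small, we get a graph. \qed

\section{Strong approximation}

Let $V$ be a space over $\QQ$ of dimension $m\geq3$, with a given isotropic vector, and let $\La$ be a unimodular $R$-lattice on $V$. We can efficiently write $\La=(Re+Rf)\perp\La_0$, with $Q(e)=Q(f)=0$ and $e\cdot f=1$. Let $z_3,\ldots,z_m$ be an orthogonal basis of $V_0=\QQ\La_0$.

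For $w\in V_0$ put $E^+_w=E(e,w)$ and $E^-_w=E(f,w)$. Let $\zeta_t$ be the rotation $e\mapsto te$, $f\mapsto t^{-1}f$ that fixes $V_0$, and let $\omega=\tau_{f-e}$, which interchanges $e$ and $f$. Then $\chi(\zeta_t)=(1,t)$, $\chi(\omega)=(-1,-2)$ and
\begin{equation}\label{rel}
\zeta_tE^\pm_w\zeta_t^{-1}=E^\pm_{t^{\pm1}w},\quad\omega E^+_w\omega=E^-_w,\quad\omega\zeta_t\omega=\zeta_{1/t},\quad\tau_{ce+f}=\zeta_{-c}\,\omega.
\end{equation}
If $Q(w)=2c\neq0$, put $n_w=E^+_wE^-_{w/c}E^+_w$. Evaluating at $e,f,w$ gives $n_w=\tau_w\tau_{ce+f}$, and so
\begin{equation}\label{sq}\zeta_{\lambda^2}=n_{\lambda w}n_w.\end{equation}
A {\em word} is a product $\gamma=E^+_{w_1}E^-_{w_2}E^+_{w_3}\cdots$, in which $w_i=0$ is allowed. The same notation is used over $\QQ_p$.

\begin{lemma} Every $\s\in\OO(V)$ can be efficiently written as $\gamma\zeta_t\omega^\eta$, where $\gamma$ is a word of length $O(m)$ and $\eta\in\{0,1\}$.

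The same decomposition of $\s\in\OO(V_p)$ can be computed in polynomial time. Suppose that, in the basis $e,f,z_i$, the entries of $\s$ have orders $\geq-h$, and that $|\ord Q(z_i)|\leq h$, where $h\geq1$. Then $|\ord t|\leq m^{O(1)}h$ and the coordinates of the $w_i$ have orders $\geq-m^{O(1)}h$.
\end{lemma}

\pf We apply Lemma 2.1 in the basis $e\pm f,z_i$. By (\ref{rel}) the factors $\zeta_t$ and $\omega$ can be moved to the right, so it is enough to treat one symmetry $\tau_u$. Write $u=\alpha e+\beta f+u_0$. Then
$$E^-_wu\cdot e=\beta-u_0\cdot w-\tfrac12\alpha Q(w).$$
The numbers $\beta$, $2u_0\cdot z_i$ and $\alpha Q(z_i)$ are integral combinations of the values of this expression at $w=0,\pm z_i$. So one of these values is nonzero and, in the $p$-adic case, has order $O(mh)$. After conjugating by the corresponding $E^-_w$ and rescaling $u$, we have $\beta=1$. Then $u=E^+_{u_0}(ce+f)$ with $c=Q(u)/2$, and $\tau_u=E^+_{u_0}\zeta_{-c}\,\omega E^+_{-u_0}$. \qed

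\begin{lemma} Given $\s\in\OO(V)$ and a positive integer $r$ prime to $S$, one can efficiently find $\s'\in\OO(V)$ such that $\s'\La_p=\s\La_p$ for $p\mid r$ and $\s'\La_p=\La_p$ for the other $p\notin S$.
\end{lemma}

\pf Write $\s=\gamma\zeta_t\omega^\eta$ and use the basis of $\La$ formed by $e,f$ and a basis of $\La_0$. By the $r$-part of a rational number we mean the part of its factorization formed by the primes dividing $r$. It is found by taking gcd's. Let $t'$ be the $r$-part of $t$. Let $g$ be the $r$-part of the product of $r$, the numerator and denominator of $t$, and the denominators of the $w_i$. For $p\mid r$, the factors of $\s$ and their inverses have entries in $g^{-2}\ZZ_p$.

By inverting modulo a power of $g$, we find $w_i'\in g^{-1}\La_0$ with $w_i'-w_i\in g^K(\La_0)_p$ for all $p\mid r$. Let $\gamma'$ be the corresponding word and $\s'=\gamma'\zeta_{t'}$. For a suitable $K=O(m)$ we have $(\gamma\zeta_{t'})^{-1}\s'\equiv1\pmod p$ whenever $p\mid r$. Since $\zeta_{t/t'}\omega^\eta$ preserves $\La_p$, this gives $\s'\La_p=\s\La_p$. At the other $p\notin S$ every factor of $\s'$ preserves $\La_p$. \qed

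If $y\in V$ and $Q(y)\in R$, consider the neighbour
$$\La(y)=Ry+\{x\in\La\mid x\cdot y\in R\}.$$
Part (i) of the next lemma does not require $V$ to be isotropic.

\begin{lemma} Let $r$ be the order of $y$ in $V/\La$.

(i) For every $p\notin S$ there is $\s_p\in\OO(V_p)$ with $\s_p\La_p=\La(y)_p$ and $\ord_p\theta(\s_p)\equiv\ord_pr\pmod2$. In particular, $\La(y)$ is unimodular.

(ii) One can efficiently find $\s\in\OO(V)$ with $\s\La=\La(y)$ and $\theta(\s)\in rR^\times\QQ^{\times2}$.
\end{lemma}

\pf If $p\nmid r$, take $\s_p=1$. So let $r>1$. The vector $x=ry$ is primitive at the primes dividing $r$, so we can find $z\in\La$ with $x\cdot z\equiv1\pmod r$. Put $u=x+rz$. Then $Q(u)\equiv2r\pmod{r^2}$.

Let $p\mid r$ and $\La^0=\{v\in\La_p\mid v\cdot x\in r\ZZ_p\}$. Then $\La_p=\La^0+\ZZ_pz$ and $\La(y)_p=\La^0+\ZZ_py$. We have $u\in\La^0$ and $u\cdot\La^0\subseteq r\ZZ_p$, so $\tau_u\La^0=\La^0$. Also $\tau_uz=(1-\kappa)z-\kappa y$, where $\kappa=2r(z\cdot u)/Q(u)\equiv1\pmod r$, and $rz\in\La^0$. Hence $\tau_u\La_p=\La(y)_p$. This proves (i).

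For (ii) apply Lemma 4.2 to $\tau_u$. For $p\notin S$ the resulting $\s$ lies in $\s_p\OO(\La_p)$, and $\theta(\OO(\La_p))\subseteq\ZZ_p^\times\QQ_p^{\times2}$ by [OM, 92:4]. \qed

\begin{theorem} Let $\e=\pm1$ and $s\in R^\times$, and let $D$ be a positive integer whose prime factors are the elements of $S$. Take matrices in any given basis of $V$. Suppose that for each $p\in S$ we can compute in polynomial time some $\rho_p\in\OO(V_p)$ such that $\chi(\rho_p)=(\e,s)$ and $D\rho_p$ is $p$-integral. Then we can efficiently find $\s\in\OO(\La)$ with $\s\equiv\rho_p\pmod{D\ZZ_p}$ for all $p\in S$.
\end{theorem}

\pf Multiply $D$ by the $S$-parts of the numerators and denominators of $s$, of the $Q(z_i)$, and of the nonzero entries of the transition matrices between our bases. The result $D_1$ is small. Put $h_p=\ord_pD_1$.

By Lemma 4.1, $\rho_p=\gamma_p\zeta_{t_p}\omega^\eta$, where $(-1)^\eta=\e$. Comparing spinor norms gives $t_p=\lambda_p^2s'$, with $s'=(-2)^\eta s$ and $\lambda_p\in\QQ_p$. By (\ref{sq}), with $w=z_3$, the factor $\zeta_{\lambda_p^2}$ can be absorbed in $\gamma_p$. So we may assume that
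$$\rho_p=\gamma_p\zeta_{s'}\omega^\eta\qquad(p\in S),$$
where the words $\gamma_p$ have the same length $O(m)$ and their vectors $w_{i,p}$ have coordinates of orders $\geq-m^{O(1)}h_p$. For $K=m^{O(1)}$ the Chinese remainder theorem gives small vectors $w_i\in\La_0$ with $w_i\equiv w_{i,p}\pmod{D_1^K\ZZ_p}$ for all $p\in S$. Let $\gamma$ be the corresponding word. Then $\s=\gamma\zeta_{s'}\omega^\eta$ lies in $\OO(\La)$. It satisfies the required congruences for a suitable $K=m^{O(1)}$. \qed

\section{Main theorem}

We first recall two results. The second is needed only for anisotropic spaces.

\medskip
\noindent{\bf Theorem} [HSX, Theorem 2.1] {\it If $N\subseteq M$ are lattices over $\ZZ_p$, then the spinor norms of the rotations $\s$ of $\QQ_pM$ with $N\subseteq\s M$ form a group.}

\medskip
\noindent{\bf Theorem} [OM, 101:8, 104:4] {\it If $V$ is an indefinite space over $\QQ$ of dimension at least $3$, then $\chi(\OO(V))=\{\pm1\}\times\QQ^\times/\QQ^{\times2}$, and $\OO'(V)$ is dense in the restricted product of the $\OO'(V_p)$ over all primes $p$.}

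\begin{theorem} There are an absolute constant $C$ and a Las Vegas algorithm with the following properties. The input consists of nonsingular symmetric integer matrices $A,B$ of sizes $m\geq3$ and $n\leq m$, with $A$ indefinite and all entries bounded by $H\geq2$, together with the primes dividing $\det A\det B$. In expected time polynomial in $m$ and $\log H$:

(i) it decides whether $X^tAX=B$ has a solution in integers;

(ii) if there is a solution and $A$ is isotropic over $\QQ$, as it always is for $m\geq5$, it returns a solution with entries at most $H^{m^C}$ in absolute value.
\end{theorem}

\pf Let $M,N$ be lattices with Gram matrices $A,B$, let $V=\QQ M$, and let $S$ be the set of primes dividing $2\det A\det B$. By Theorem 3.7 we may assume that $N\subseteq V$, and that an isotropic vector of $V$ is known if there is one. Let $W=(\QQ N)^\perp$. If $\dim W=2$, let $\delta\in R^\times$ be the squarefree integer in the class of $-\det W$. For every prime $p$ put
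$$\XX_p=\{\s\in\OO(V_p)\mid N_p\subseteq\s M_p\}.$$
By Witt's theorem $M$ represents $N$ iff some $\s\in\OO(V)$ lies in every $\XX_p$, and then $\s^{-1}$ gives the representation. A necessary condition is that
\begin{equation}\label{ob}
\text{some $(\e,t)\in\{\pm1\}\times\QQ^\times$ lies in $\chi(\XX_p)$ for every prime $p$.}
\end{equation}
The proof has three steps. We determine the sets $\chi(\XX_p)$, we test (\ref{ob}), and we pass from $(\e,t)$ to $\s$. Matrices are taken in the basis of $M$.

\begin{lemma} For $p\in S$ one can compute in polynomial time the set $\chi(\XX_p)$ and, for each of its elements, a preimage $\rho_p\in\XX_p$. One can also find a small positive integer $D_0$, independent of $p$, such that $D_0\rho_p^{\pm1}$ are $p$-integral.
\end{lemma}

\pf Let $K=M\cap W$, $c=|\det M\det N|\prod_{p\in S}p^5$ and $N'=N\perp cK$. Define $\XX'_p\subseteq\XX_p$ with $N'$ in place of $N$. We claim that $\chi(\XX'_p)=\chi(\XX_p)$.

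Let $\s\in\XX_p$, $K'=\s M_p\cap W_p$ and $h=\ord_p(\det M\det N)$. If $\bar N$ is the saturation of $N_p$ in $\s M_p$, then $\s M_p/(\bar N\perp K')$ embeds in $\bar N^\sharp/\bar N$. This gives $\ord\det K'\leq h$. Let $\Gamma\supseteq K'$ be a $\ZZ_p$-maximal lattice on $W_p$. Then $2\Gamma\subseteq K'^\sharp$, so $p^{h+1}\Gamma\subseteq K'$.

All $\ZZ_p$-maximal lattices on $W_p$ are isometric [OM, 91:2]. Hence $\tau_0K_p\subseteq\Gamma$ for some $\tau_0\in\OO(W_p)$. For the same reason every square class represented by $W_p$ contains some $Q(u)$ with $u\in\Gamma$ and $\ord Q(u)\leq1$. For such $u$ we have $p\tau_u\Gamma\subseteq\Gamma$. The group $\chi(\OO(W_p))$ has exponent at most $2$ and order at most $16$. So multiplying $\tau_0$ by at most four of these symmetries gives $\tau\in\OO'(W_p)$ with $p^4\tau K_p\subseteq\Gamma$. Then $\tau(cK_p)\subseteq K'$. Extending $\tau$ by the identity on $N_p$, we get $\tau^{-1}\s\in\XX'_p$. This proves the claim.

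The elements of $\XX'_p$ are the inverses of the isometries of $V_p$ that extend the representations $N'_p\to M_p$. So Theorem 2.6 and Lemma 2.1(ii) give $\chi(\XX_p)$ and the $\rho_p$. If $d$ is a small positive integer with $dM\subseteq N'$, then $d\rho_p^{-1}$ is $p$-integral. As $\rho_p=A^{-1}(\rho_p^{-1})^tA$, we may take $D_0=d|\det A|$. \qed

For $p\notin S$ let $G_p$ be $\ZZ_p^\times\QQ_p^{\times2}$ if $\dim W\leq1$, the group $\{t\mid(t,\delta)_p=1\}$ if $\dim W=2$, and $\QQ_p^\times$ if $\dim W\geq3$.

\begin{lemma} One can efficiently find a positive integer $r$ such that $\chi(\XX_p)=\{\pm1\}\times rG_p$ for all $p\notin S$. If $V$ is isotropic, one can also efficiently find $\s_1\in\OO(V)$ with $N\subseteq\s_1(RM)$ and $\theta(\s_1)\in rR^\times\QQ^{\times2}$.
\end{lemma}

\pf Let $y_1,\ldots,y_n$ be the basis of $N$. Put $\La^{(0)}=RM$ and $\La^{(j)}=\La^{(j-1)}(y_j)$. Since $N$ is integral,
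$$\La^{(j)}=Ry_1+\cdots+Ry_j+\{x\in RM\mid x\cdot y_i\in R\text{ for }i\leq j\}.$$
This formula gives uniformly small bases for all the $\La^{(j)}$, and it shows that $N\subseteq\La^{(n)}$. Let $r$ be the product of the orders of the $y_j$ modulo $\La^{(j-1)}$. Multiplying the isometries given by Lemma 4.3(ii), we get $\s_1$.

By Lemma 4.3(i), for $p\notin S$ there is $\s_p\in\XX_p$ with $\ord_p\theta(\s_p)\equiv\ord_pr\pmod2$. If $\s\in\XX_p$, then $N_p$ splits both $\s M_p$ and $\s_pM_p$. The complements are unimodular lattices on $W_p$, so they are isometric [OM, 92:1]. Thus $\XX_p=\OO(W_p)\s_p\OO(M_p)$. Now $\chi(\OO(M_p))=\{\pm1\}\times\ZZ_p^\times\QQ_p^{\times2}$, the space $W_p$ has an orthogonal basis with unit values, and $\theta(\OO^+(W_p))=G_p$ if $\dim W\geq2$. The formula follows. \qed

\begin{lemma} Condition (\ref{ob}) can be tested efficiently. If it holds, one can efficiently find a pair $(\e,t)$ with $t=sar$ and $s\in R^\times$. Here $a=1$ if $\dim W\neq2$, while if $\dim W=2$ then $a$ is positive, prime to $S$ and comes with a square root $b$ of $\delta$ modulo $a$.
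\end{lemma}

\pf We try both values of $\e$. For $p\in S$ we know the set $\Theta_p=\{t\mid(\e,t)\in\chi(\XX_p)\}$, and we may assume that all these sets are nonempty. If $\rho\in\XX_p$ has determinant $\e$, we apply the theorem of [HSX] to $N_p\subseteq\rho M_p$. It shows that $\Theta_p$ is a coset of a subgroup of $\QQ_p^\times/\QQ_p^{\times2}$. This subgroup contains $\theta(\OO^+(W_p))$.

If $\dim W\geq3$, then $\Theta_p=\QQ_p^\times$ and we take $t=r$.

If $\dim W\leq1$, the conditions outside $S$ say that $t=sr$ modulo squares, with $s\in R^\times$. The conditions at $S$ form a linear system over $\FF_2$ for the sign and the exponents of $s$.

If $\dim W=2$, the conditions outside $S$ say that $(t/r,\delta)_p=1$. The condition at $p\in S$ either is empty or prescribes $(t/r,\delta)_p$. By Hilbert reciprocity it is necessary that the prescribed signs extend to a family $(\e_v)$ as in Lemma 3.3, which is checked at once. If they do, that lemma gives $t/r=sa$. \qed

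We now finish the proof of Theorem 5.1. Suppose that $(\e,t)$ satisfies (\ref{ob}).

Let $V$ be anisotropic. Take $\s_1\in\OO(V)$ with $\chi(\s_1)=(\e,t)$. The sets $\s_1^{-1}\XX_p\cap\OO'(V_p)$ are open and nonempty, and almost all of them contain $\OO'(M_p)$. By strong approximation some $\s_2\in\OO'(V)$ lies in all of them. Then $\s_1\s_2$ lies in every $\XX_p$, so $M$ represents $N$.

Let $V$ be isotropic and take $\s_1$ from Lemma 5.3. If $a>1$, we first modify $\s_1$. Write $\La=\s_1(RM)=RN\perp K$. Here $K$ is binary and unimodular over $R$, and $\det K\in-\delta R^{\times2}$. By Lemma 3.1 we find $y\in K$ with $Q(y)$ prime to $a$. There is $y'\in K$ orthogonal to $y$ with $Q(y')=-\delta Q(y)$. Lift $b$ so that $b^2\equiv\delta\pmod{a^2}$ and put $z=(by+y')/a$. Then $Q(z)\in R$, and $z$ has order $a$ modulo $\La$, because $az\cdot y=bQ(y)$ is prime to $a$. As $z\perp N$, we have $N\subseteq\La(z)$. We multiply $\s_1$ on the left by the isometry $\La\to\La(z)$ of Lemma 4.3(ii). So in all cases
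$$N\subseteq\s_1(RM),\qquad\theta(\s_1)\in tR^\times\QQ^{\times2}.$$

For $p\in S$ take $\rho_p\in\XX_p$ with $\chi(\rho_p)=(\e,t)$, by Lemma 5.2. Then $\chi(\s_1^{-1}\rho_p)=(\e\det\s_1,s_1)$ with $s_1\in R^\times$ independent of $p$. We compute $s_1$ as the signed $S$-part of $t\theta(\s_1)$, using Lemma 2.1(i). Take a small $D$, with the elements of $S$ as its prime factors, such that $D(\s_1^{-1}\rho_p)^{\pm1}$ are $p$-integral for all $p\in S$. Theorem 4.4 gives $\s_2\in\OO(RM)$ with $\s_2\equiv\s_1^{-1}\rho_p\pmod{D\ZZ_p}$ for all $p\in S$.

Put $\s=\s_1\s_2$. For $p\in S$ the isometry $\rho_p^{-1}\s$ is $p$-integral, so $\s M_p=\rho_pM_p\supseteq N_p$. Also $\s(RM)=\s_1(RM)\supseteq N$. Hence $N\subseteq\s M$, and the matrix of $\s^{-1}:N\to M$ is a solution $X$. It was obtained in a bounded number of efficient steps, so it is small. \qed

\section{The equivalence problem}

If $m=n$ and $\det A=\det B$, every solution of (\ref{main}) lies in ${\rm GL}_m(\ZZ)$. So Theorem 5.1 finds integral equivalences. Indefinite unimodular forms are isotropic and leave nothing to factor, which gives the following.

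\begin{corollary} An equivalence between two equivalent indefinite unimodular forms of rank $m\geq3$ can be found in expected time polynomial in the length of the input.
\end{corollary}

For general determinants the factorization is necessary.

\begin{theorem} The following problems reduce to each other in random polynomial time:

(i) factoring integers;

(ii) finding an equivalence between two equivalent indefinite integral forms of rank $m\geq5$;

(iii) finding a solution of a solvable equation (\ref{main}), with $A$ indefinite and $m\geq5$.

\noindent This holds both for variable $m$ and for each fixed $m\geq5$.
\end{theorem}

\pf Problem (ii) is a case of (iii), which reduces to (i) by Theorem 5.1. We reduce (i) to (ii) by Rabin's method of extracting square roots. Let $q>1$ be odd and not a prime power. Choose a random unit $x$ modulo $q$ and let $a$ be the least positive residue of $x^2$. Put
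$$A_a=\begin{pmatrix}-2a&q\\q&0\end{pmatrix}\perp\hh\perp I_{m-4}.$$
Consider the lattice $\La$ of $2\times2$ integer matrices, with $Q=2\det$, and its sublattices $\La_v=\{y\mid y\cdot v\equiv0\pmod q\}$. For $v=\diag(1,a)$ the Gram matrix of $\La_v$ consists of the first two summands of $A_a$. Take $g\in{\rm SL}_2(\ZZ)$ congruent to $\diag(x^{-1},x)$ modulo $q$. Left multiplication by $g$ is an isometry from $\La_I=\La_{xI}$ onto $\La_v$. So $A_a$ and $A_1$ are equivalent.

Suppose that $X^tA_aX=A_1$. Then $q^2A_a^{-1}=X(q^2A_1^{-1})X^t$. Modulo $q$, the only nonzero entry of $q^2A_a^{-1}$ is $2a$, in position $(2,2)$. Hence $X_{22}^2\equiv a\pmod q$. Since $X$ was found from $a$ and $q$ alone, $\gcd(x-X_{22},q)$ is a proper factor of $q$ with probability at least $1/2$. \qed

\section{Remarks}

{\bf 1. Search bounds and complexity classes}

The existence of a solution bounded by $H^{m^C}$ does not depend on knowing any factorization. For fixed $m=n$ it is the isotropic case of the theorem of Li and Margulis, with an unspecified exponent. Theorem 5.1 makes the bound uniform in $m$ and $n$.

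The factorization and the random bits of a short run certify either answer of the algorithm. So, for indefinite $A$ and $m\geq3$, the solvability of (\ref{main}) is in ${\rm NP}\cap{\rm coNP}$. By Shor's algorithm [Sh], the problems of Theorem 6.2 can be solved in quantum polynomial time.

\medskip
\noindent{\bf 2. The remaining cases}

We do not know how to find a solution in polynomial time when $A$ is indefinite and anisotropic of rank $3$ or $4$. There are then no rational Eichler transformations. For $m=2$ the bound of Theorem 5.1 is false: the least solution of $x^2-5^{2k+1}y^2=-1$ has exponentially many digits [L].

Theorem 2.6 holds over every dyadic field, without any assumption on ramification. The global arguments are given here only over $\ZZ$.

\medskip
\noindent{\bf 3. The constants}

The exhaustive searches in Lemmas 2.5 and 3.5 take place in bounded rank, but they are large. We have made no attempt to reduce the constants or the degree of the running time.

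\section*{References}

\noindent[B1] C. N. Beli, A new approach to classification of integral quadratic forms over dyadic local fields, arXiv:0903.3726.

\noindent[B2] C. N. Beli, Representations of quadratic lattices over dyadic local fields, arXiv:1905.04552.

\noindent[B3] C. N. Beli, Relative integral spinor norm groups over dyadic local fields, arXiv:2603.01671.

\noindent[BKM] S. Brandhorst, M. Kirschmer and G. Mezzedimi, On hyperbolic lattices whose reduced automorphism group is virtually abelian, arXiv:2507.20743.

\noindent[BS] W. Bosma and P. Stevenhagen, On the computation of quadratic 2-class groups, J. Th\'eor. Nombres Bordeaux 8 (1996), 283--313.

\noindent[C] P. Castel, Solving quadratic equations in dimension 5 or more without factoring, ANTS X, Open Book Series 1 (2013), 213--233.

\noindent[CS] J. H. Conway and N. J. A. Sloane, Sphere Packings, Lattices and Groups, Springer-Verlag, New York (1988).

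\noindent[D] R. Dietmann, Polynomial bounds for equivalence of quadratic forms with cube-free determinant, Math. Proc. Cambridge Philos. Soc. 143 (2007), 521--532.

\noindent[DH] M. Dutour Sikiri\'c and K. Hulek, Moduli of polarized Enriques surfaces -- computational aspects, arXiv:2302.01679.

\noindent[H] R. Hartung, Computational problems of quadratic forms: complexity and cryptographic perspectives, Ph.D. thesis, Goethe-Universit\"at Frankfurt.

\noindent[HSX] J. S. Hsia, Y. Y. Shao and F. Xu, Representations of indefinite quadratic forms, J. Reine Angew. Math. 494 (1998), 129--140.

\noindent[IS] G. Ivanyos and \'A. Sz\'ant\'o, Lattice basis reduction for indefinite forms and an application, Discrete Math. 153 (1996), 177--188.

\noindent[KLS] M. Kirschmer, C. Ling and A. Sadreddin, Cryptanalysis of definite and indefinite lattice isomorphism problems with applications to DEFI, Cryptology ePrint Archive 2026/890.

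\noindent[L] J. C. Lagarias, On the computational complexity of determining the solvability or unsolvability of the equation $X^2-DY^2=-1$, Trans. Amer. Math. Soc. 260 (1980), 485--508.

\noindent[LLL] A. K. Lenstra, H. W. Lenstra and L. Lov\'asz, Factoring polynomials with rational coefficients, Math. Ann. 261 (1982), 515--534.

\noindent[LM] H. Li and G. A. Margulis, Effective estimates on integral quadratic forms: Masser's conjecture, generators of orthogonal groups, and bounds in reduction theory, Geom. Funct. Anal. 26 (2016), 874--908.

\noindent[OM] O. T. O'Meara, Introduction to Quadratic Forms, Springer-Verlag, Berlin (1963).

\noindent[OM1] O. T. O'Meara, The integral representations of quadratic forms over local fields, Amer. J. Math. 80 (1958), 843--878.

\noindent[S] D. Simon, Quadratic equations in dimensions 4, 5 and more, preprint (2005).

\noindent[Sh] P. W. Shor, Polynomial-time algorithms for prime factorization and discrete logarithms on a quantum computer, SIAM J. Comput. 26 (1997), 1484--1509.

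\noindent[T] D. E. Taylor, The Geometry of the Classical Groups, Heldermann, Berlin (1992).

\noindent[TZ] J. Thorner and A. Zaman, A unified and improved Chebotarev density theorem, Algebra Number Theory 13 (2019), 1039--1068.

\end{document}
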